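\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cov}{Cov}
\def\ee{\varepsilon}
\def\e{\mathrm{e}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\uR{\underline{R}}
\def\oR{\overline{R}}
\def\udmu{\underline{d}_\mu}
\def\odmu{\overline{d}_\mu}

\begin{document}
\title[Recurrence rate, mixing and hyperbolicity]{Recurrence rate in polynomially mixing systems and for hyperbolic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

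\begin{abstract}
We determine how fast correlations have to decay to force the recurrence rates of a measure preserving system to equal its pointwise dimensions. For a measure of dimension $d>0$, decay of order $n^{-p}$ for Lipschitz observables suffices as soon as $p>1+2/d$, with no assumption on the map. The exponent $1+2/d$ cannot be lowered, even for $C^\infty$ diffeomorphisms with positive entropy. For ergodic hyperbolic measures we show that no mixing is needed, which proves a conjecture of Barreira and Saussol.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rates of mixing}

Throughout, $X$ is a Borel subset of some $\RR^N$ and $f\colon X\to X$ is a Borel map preserving a probability measure $\mu$. Compact manifolds are regarded as embedded in a Euclidean space, and $B(x,r)$ is the open ball in $X$. For $0\le\alpha\le1$ put
\[
\|\phi\|_\alpha=\sup|\phi|+\sup_{x\ne y}\frac{|\phi(x)-\phi(y)|}{|x-y|^\alpha}.
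\]
The speed of mixing is measured by inequalities of the form
\begin{equation}\label{eq:doc}
|\cov(\phi\circ f^n,\psi)|\le\|\phi\|_\alpha\|\psi\|_\beta\,\theta_n ,
\end{equation}
where the covariance is taken with respect to $\mu$. When \eqref{eq:doc} holds with $\alpha=\beta=1$ for all bounded Lipschitz functions, we say that \emph{correlations decay at the rate} $\theta_n$. The decay is \emph{super-polynomial} if $\theta_n=O(n^{-p})$ for every $p$.

\subsection{Return times and dimensions}

Let $\tau_r(x)=\inf\{n\ge1\colon|f^nx-x|<r\}$. The recurrence rates $\uR(x)$, $\oR(x)$ and the pointwise dimensions $\udmu(x)$, $\odmu(x)$ are the lower and upper limits, as $r\to0$, of
\[
\frac{\log\tau_r(x)}{\log(1/r)}
\qquad\text{and}\qquad
\frac{\log\mu(B(x,r))}{\log r}
\]
respectively. We write $R$ for the common value of $\uR$ and $\oR$ when they agree, and $HD(\mu)$ for the Hausdorff dimension of $\mu$. After the works of Boshernitzan~\cite{bo} and of Ornstein and Weiss~\cite{ow}, Barreira and Saussol obtained a general comparison.

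\begin{proposition}[\cite{bs}]\label{pro:bs}
One has $\uR\le\udmu$ and $\oR\le\odmu$ $\mu$-a.e.
\end{proposition}

The problem is to know when
\begin{equation}\label{eq:goal}
\uR=\udmu\quad\text{and}\quad\oR=\odmu .
\end{equation}
Saussol~\cite{sa} proved that \eqref{eq:goal} holds a.e.\ for (piecewise) Lipschitz maps with positive entropy and (local) super-polynomial decay. He remarked that for smooth maps the rate $n^{-p}$ is enough when
\begin{equation}\label{eq:old}
p>1+(N+2)\lambda_\mu^+/h_\mu,
\end{equation}
where $\lambda^+_\mu$ is the largest Lyapunov exponent and $h_\mu$ the entropy. Rousseau and Saussol~\cite{rs} kept super-polynomial decay and dropped the other hypotheses, obtaining \eqref{eq:goal} a.e.\ on $\{\udmu>0\}$.\footnote{They work with observations and with non-instantaneous rates. For the identity observation these are the usual rates at every non-periodic point.} They left open the case $\udmu=0<\odmu$.

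Polynomial rates have been treated in the presence of more structure. P\`ene and Saussol~\cite{ps} proved \eqref{eq:goal} for SRB measures of a class of Young towers. Kirsebom, Kunde and Persson~\cite{kkp} ruled out fast returns for interval maps with summable correlations of $L^1$ against $BV$. In the opposite direction, Galatolo, Rousseau and Saussol~\cite{grs} found polynomially mixing skew products for which \eqref{eq:goal} fails. The decay exponents that they establish for Lipschitz observables are smaller than $1/2$.

\subsection{Statement of the results}

Our first theorem shows that a polynomial rate depending only on the dimension of the measure is sufficient.

\begin{theorem}\label{thm:A}
Let $V\subset X$ be open in $X$ and let $\alpha,\beta\in[0,1]$, not both zero. Assume that \eqref{eq:doc} holds for all bounded Lipschitz functions supported in $V$. If $s>0$ and
\[
\sum_n\theta_n^{s/(s+\alpha+\beta)}<\infty,
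\]
then \eqref{eq:goal} holds $\mu$-a.e.\ on $V\cap\{\udmu>s\}$.

In particular, if correlations decay at the rate $O(n^{-p})$, then \eqref{eq:goal} holds at $\mu$-a.e.\ $x$ such that $\udmu(x)>0$ and
\[
p>1+2/\udmu(x).
\]
\end{theorem}

The hypotheses of the main theorem of~\cite{sa} imply $\udmu>0$ a.e., so that theorem is a special case. Condition \eqref{eq:old} is improved as well, because $\udmu\ge h_\mu/\lambda^+_\mu$ in its setting.

\begin{example}
If $\mu$ is absolutely continuous on a compact manifold of dimension $k$, any $p>1+2/k$ gives $R=k$ a.e. If one rate $O(n^{-p})$ with $p>1$ holds for H\"older observables of every exponent, then \eqref{eq:goal} holds a.e.\ on $\{\udmu>0\}$.
\end{example}

The threshold in Theorem~\ref{thm:A} is exact, for every value of the dimension.

\begin{theorem}\label{thm:B}
Let $d>0$. There exist systems $(X,f,\mu)$ of each of the following kinds, with $X$ compact and $h_\mu(f)>0$.
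\begin{itemize}
\item[(i)] For any given $p<1+2/d$ and $\ee>0$: $f$ is a $C^\infty$ diffeomorphism of a manifold, correlations decay at the rate $O(n^{-p})$, and $\mu$-a.e.
\[
d\le\udmu\le\odmu\le d+\ee,\qquad\oR\le\ee .
\]
\item[(ii)] $f$ is a homeomorphism, correlations decay at the rate $O(n^{-1-2/d})$, and $\mu$-a.e.\ $\udmu=\odmu=d$ while $R=0$.
\item[(iii)] $f$ is a homeomorphism, the decay of correlations is super-polynomial, and $\mu$-a.e.\ $\udmu=0$ and $\odmu=d$ while $R=0$.
\end{itemize}
\end{theorem}

Thus for measures of pointwise dimension $d$, the rate $O(n^{-p})$ forces $R=d$ if and only if $p>1+2/d$. Item (iii) settles in the negative the case left open in~\cite{rs}.

The measures in (i) have some zero Lyapunov exponents. When there are none, that is when $\mu$ is \emph{hyperbolic}, the mixing hypothesis can be removed altogether.

\begin{theorem}\label{thm:C}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a compact manifold, $\alpha>0$. Every ergodic hyperbolic measure $\mu$ satisfies $R=HD(\mu)$ $\mu$-a.e.
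\end{theorem}

This was conjectured by Barreira and Saussol; see the account in Varandas~\cite{va}. It was known for equilibrium states on locally maximal hyperbolic sets~\cite{bs}, under super-polynomial decay or zero entropy~\cite{sa}, and for the towers of~\cite{ps}. The analogue for interval maps is in~\cite{stv}.

Here is the plan of the proofs. Theorems~\ref{thm:A} and~\ref{thm:C} both come from showing that a ball around $x$ which comfortably contains $f^nx$ cannot have measure much smaller than $1/n$. In Section~\ref{sec:mix} we cover the space by small balls as in~\cite{sa}, at a scale depending on $n$ as in~\cite{rs}. The gain comes from applying \eqref{eq:doc} to all the balls at once, with random signs, so that their number does not enter the estimate. In Section~\ref{sec:hyp} we replace mixing by the weak independence contained in the Shannon--McMillan--Breiman theorem. Conditioning on one side of a symbolic sequence for this purpose is an idea from the study of exact repetitions of words, see Kontoyiannis~\cite{ko}. Section~\ref{sec:ex} is devoted to Theorem~\ref{thm:B}.

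\section{Polynomial mixing excludes early returns}\label{sec:mix}

\begin{definition}
A point $x$ has \emph{no early returns} if for every $\ee>0$ and all sufficiently large $n$
\begin{equation}\label{eq:early}
\mu\big(B(x,8|f^nx-x|)\big)>n^{-1-\ee}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:early}
The equalities \eqref{eq:goal} hold at $\mu$-a.e.\ point with no early returns.
\end{lemma}

\begin{proof}
A ball of radius zero is empty, so such a point $x$ is not periodic, and $\tau_r(x)\to\infty$ as $r\to0$. Taking $n=\tau_r(x)$ in \eqref{eq:early} gives $\mu(B(x,8r))\ge\tau_r(x)^{-1-\ee}$ for small $r$; this is trivial if $\tau_r(x)=\infty$. Hence $\udmu(x)\le(1+\ee)\uR(x)$ and $\odmu(x)\le(1+\ee)\oR(x)$. Let $\ee\to0$ and use Proposition~\ref{pro:bs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $\kappa=\alpha+\beta$ and fix $\ee>0$. As $r_0\in(0,1)$ decreases to $0$, the sets
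\[
G=\{x\colon B(x,4r_0)\subset V\text{ and }\mu(B(x,4r))\le r^s\text{ for all }r\le r_0\}
\]
cover $V\cap\{\udmu>s\}$. Let $\rho_n=\max(\theta_n^{1/(s+\kappa)},n^{-2/s})$. Then $\sum_n\rho_n^s<\infty$ and $\theta_n\rho_n^{-\kappa}\le\rho_n^s$.

Take $n$ so large that $\rho_n\le r_0$. Let $E_n$ be the set of $x\in G$ for which $|f^nx-x|<r_0/2$ and \eqref{eq:early} fails. By Lemma~\ref{lem:signs} below, the points of $E_n$ with $|f^nx-x|<\rho_n$ have measure at most $2C\rho_n^s$. Every other point of $E_n$ satisfies $r/2\le|f^nx-x|<r$ for some $r=2^j\rho_n\le r_0$ with $j\ge1$, and then $\mu(B(x,4r))\le n^{-1-\ee}$. There are $O(\log n)$ such values of $j$. By the same lemma each contributes at most $C(n^{-1-\ee}+2^{-j\kappa}\rho_n^s)$. Therefore
\[
\mu(E_n)=O(\rho_n^s+n^{-1-\ee}\log n),
\]
and a.e.\ $x\in G$ lies in finitely many $E_n$. For $x$ in the support of $\mu$, \eqref{eq:early} also holds at all large times $n$ with $|f^nx-x|\ge r_0/2$. Since $r_0$ and $\ee$ are arbitrary, Lemma~\ref{lem:early} gives the first assertion.

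If $\kappa=2$ and $\theta_n=O(n^{-p})$ with $p>1$, the series in the theorem converges for every $s>2/(p-1)$. This gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:signs}
Assume \eqref{eq:doc} for bounded Lipschitz functions supported in $V$. Let $0<r\le1$, and let $E$ be a Borel set such that $B(x,4r)\subset V$ and $\mu(B(x,4r))\le M$ for all $x\in E$. Then
\[
\mu(\{x\in E\colon|f^nx-x|<r\})\le C\,(M+\theta_nr^{-\alpha-\beta}),
\]
where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $r$-separated subset of $E$. Choose $r^{-1}$-Lipschitz functions $\phi_i$ with $1_{B(x_i,2r)}\le\phi_i\le1_{B(x_i,3r)}$. By a volume comparison, at most $7^N$ of them are nonzero at any point. If $x\in E$ and $|f^nx-x|<r$, then $\phi_i(f^nx)\phi_i(x)=1$ for some $i$. The measure to be estimated is therefore at most the supremum, over finite sets $I$ of indices, of
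\[
\sum_{i\in I}\Big(\int\phi_i\,d\mu\Big)^2+\sum_{i\in I}\cov(\phi_i\circ f^n,\phi_i).
\]
The first sum is at most $M\sum_i\int\phi_i\,d\mu\le7^NM$.

The second sum is the average of $\cov(\Phi\circ f^n,\Phi)$ over all choices of signs in $\Phi=\sum_{i\in I}\pm\phi_i$. Each such $\Phi$ is supported in $V$ and satisfies
\[
|\Phi|\le7^N,\qquad|\Phi(y)-\Phi(z)|\le2\cdot7^N\min(1,|y-z|/r).
\]
Hence $\|\Phi\|_\alpha\|\Phi\|_\beta\le9\cdot7^{2N}r^{-\alpha-\beta}$, and \eqref{eq:doc} completes the proof.
\end{proof}

\section{Hyperbolicity excludes early returns}\label{sec:hyp}

For a partition $\xi$ write $\xi_a^b=\bigvee_{a\le i\le b}f^{-i}\xi$, and let $\xi_a^b(x)$ be the atom containing $x$. Hyperbolicity will only serve to provide exact dimensionality and a partition with exponentially small cylinders.

\begin{proposition}\label{pro:code}
Let $f$ be invertible and Lipschitz, and let $\mu$ be ergodic. Let $\xi$ be a countable partition of finite entropy and $\Gamma$ a set of positive measure. Assume that for some $c>0$ and $\ell_0$
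\[
\diam\xi_{-\ell}^{\ell}(x)\le\e^{-c\ell}\qquad\text{for all }x\in\Gamma\text{ and }\ell\ge\ell_0 .
\]
Then $\mu$-a.e.\ point of $\Gamma\cap\{\udmu>0\}$ has no early returns.
\end{proposition}

\begin{proof}
Fix $s>0$ and $\ee\in(0,1)$. For large $n$ put $\rho_n=n^{-2/s}$ and $\ell=\lceil\frac{2}{cs}\log n\rceil$. Let $P_n(x)=\xi_{-\ell}^\ell(x)$ and $Q_n(x)=\xi_{\ell+1}^{2n}(x)$, and let $\cF_n$ be the $\sigma$-algebra generated by the $f^{-i}\xi$, $i>\ell$. We claim that for a.e.\ $x\in\Gamma$ and all large $n$:
\begin{itemize}
\item[(a)] $\diam P_n(x)\le\rho_n$;
\item[(b)] $\diam f^nQ_n(x)\le\rho_n$;
\item[(c)] $\mu(P_n(x)\,|\,\cF_n)(x)\le n^{\ee/2}\mu(P_n(x))$.
\end{itemize}

Property (a) follows from the choice of $\ell$.

For (b), let $n'\le n$ be the last time at which the orbit of $x$ visits $\Gamma$. By the ergodic theorem $n-n'=o(n)$. With $m=\lfloor n/2\rfloor$ we thus have $f^{n'}Q_n(x)\subset\xi_{-m}^m(f^{n'}x)$ for large $n$. As $f$ is Lipschitz, $\diam f^nQ_n(x)\le\e^{-cm+o(n)}$.

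For (c), let $h=h_\mu(f,\xi)$ and let $I$ be the conditional information function of $\xi$ given $\xi_1^\infty$. It is integrable, with mean $h$. The chain rule and the ergodic theorem for $f$ and $f^{-1}$ give
\[
-\log\mu(P_n(x)\,|\,\cF_n)(x)=\sum_{|i|\le\ell}I(f^ix)=2\ell h+o(\ell).
\]
By the two-sided Shannon--McMillan--Breiman theorem, $-\log\mu(P_n(x))$ is also $2\ell h+o(\ell)$. Since $\ell=O(\log n)$, (c) follows.

Now put $M=n^{-1-\ee}$ and $\delta_n(x)=\max(\rho_n,|f^nx-x|)$. Let $E_n$ be the set of points satisfying (a), (b), (c) and $\mu(B(x,8\delta_n(x)))\le M$. For each atom $Q$ of $\xi_{\ell+1}^{2n}$ choose a point $y_Q\in f^nQ$. Let $S_Q$ be the union of the closed balls centered at $y_Q$ that have measure at most $M$. These balls are nested, so $\mu(S_Q)\le M$.

Let $x\in E_n$, $Q=Q_n(x)$ and $\delta=\delta_n(x)$. By (b), $|x-y_Q|\le2\delta$. So the closed ball of center $y_Q$ and radius $3\delta$ lies in $B(x,8\delta)$, and by (a) it contains $P_n(x)$. Hence $P_n(x)\subset S_Q$.

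It follows that $E_n\subset\bigcup_P(P\cap A_P)$, where $P$ runs over the atoms of $\xi_{-\ell}^\ell$ and
\[
A_P=\{x\colon P\subset S_{Q_n(x)}\text{ and }\mu(P\,|\,\cF_n)(x)\le n^{\ee/2}\mu(P)\}.
\]
Each $A_P$ belongs to $\cF_n$. Therefore
\[
\begin{split}
\mu(E_n)&\le\sum_P\int_{A_P}\mu(P\,|\,\cF_n)\,d\mu
\le n^{\ee/2}\sum_P\mu(P)\mu(A_P)\\
&\le n^{\ee/2}\int\mu(S_{Q_n(x)})\,d\mu(x)\le n^{-1-\ee/2}.
\end{split}
\]
By the Borel--Cantelli lemma and the claim, a.e.\ $x\in\Gamma$ satisfies $\mu(B(x,8\delta_n(x)))>n^{-1-\ee}$ for large $n$. If $\udmu(x)>s$, then also $\mu(B(x,8\rho_n))\le n^{-2}$ for large $n$. This forces $\delta_n(x)=|f^nx-x|$ and gives \eqref{eq:early}. Finally let $s$ and $\ee$ tend to $0$.
\end{proof}

We use two facts from Barreira, Pesin and Schmeling~\cite{bps}. The first is contained in their Main Theorem. The second is formula (12) in their Section~4, and concerns a partition constructed by Ledrappier and Young~\cite{ly}.

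\begin{proposition}[\cite{bps}]\label{pro:bps}
Under the hypotheses of Theorem~\ref{thm:C}, $\udmu=\odmu=HD(\mu)$ $\mu$-a.e. Moreover, for each $\eta>0$ there are a countable partition $\xi$ of finite entropy, a set $\Gamma$ with $\mu(\Gamma)>1-\eta$, and integers $a,n_0\ge1$ such that $\xi_{-an}^{an}(x)\subset B(x,\e^{-n})$ for all $x\in\Gamma$ and $n\ge n_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $HD(\mu)=0$, Propositions~\ref{pro:bs} and~\ref{pro:bps} give $R=0$ a.e. Otherwise $\udmu>0$ a.e., and Proposition~\ref{pro:code} applies to $\xi$ and $\Gamma$ with $c=1/(2a)$. By Lemma~\ref{lem:early}, $R=HD(\mu)$ a.e.\ on $\Gamma$. Let $\eta\to0$.
\end{proof}

\section{Early returns up to the critical rate}\label{sec:ex}

We first explain the idea. The digits of a point of a torus are grouped in blocks, and deeper blocks are refreshed more rarely. For a time a little longer than $2^m$, the first $m$ digits keep changing while the following ones are, in effect, a fixed random function of them. When the first $m$ digits come back, the whole point comes back. However, if the random function has pairwise independent values, Lipschitz observables detect this only on an event of probability about $2^{-m}$, and only at the scale $2^{-m/d}$. Their covariance at time $n\approx2^m$ is then about $2^{-m}2^{-2m/d}\approx n^{-1-2/d}$.

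As random functions we use the affine maps of a finite field, as in universal hashing~\cite{cw}. To obtain a smooth map, the changes are fed to the torus one digit at a time by a horseshoe. They are masked by noise, so that the horseshoe does not reveal them.

\subsection{A stationary process on the torus}

Fix an integer $D\ge d$. For $i\ge1$ let $v_i$ be $2^{-\lceil i/D\rceil}$ times the basis vector of $\RR^D$ whose index is congruent to $i$ modulo $D$. Note that $|v_i|\le2^{-i/D}$. For each $c$, the sums of the subsets of $\{v_1,\dots,v_c\}$ are distinct in $\T^D$ and form a subgroup. We call such a sum the \emph{expansion} of the corresponding element.

The three examples differ only by the parameters in the table below. We set $m_k=0$ for $k\le0$, and the formula for $c_j$ applies when $m_k<j\le m_{k+1}$, $k\ge0$.
\[
\begin{array}{c|c|c|c}
 & m_k\ (k\ge1) & c_j & \lambda_W\ (W\ge0)\\ \hline
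\text{(i)} & K^k & \lceil Dj/d\rceil & L^{-W}\\
\text{(ii)} & 4^{k^2} & \lceil Dj/d\rceil+Am_{k-1} & 8^{-W^2}\\
\text{(iii)} & 4^{k^2} & \lceil Dj/d\rceil+km_k & 8^{-W^2}
\end{array}
\]
Here $A=\lceil D(2+3/d)\rceil$, while $K$, a positive multiple of $4$, and $L\ge8$ will be chosen at the end. In all cases $c_j$ is strictly increasing, and
\[
c_j\ge j,\qquad c_{m_k}=O(m_k),\qquad m_{k+1}\ge4m_k,\qquad m_{k+5}=o(m_k^2).
\]
Constants denoted $C$ or $c$ may depend on all these parameters.

For $l\ge1$ let $\FF_l$ be the field with $2^{(m_l-m_{l-1})/2}$ elements. Identify $\FF_l^2$ with the set of binary words $w=(w_j)_{m_{l-1}<j\le m_l}$, the first coordinate giving the first half of the word, and $0\in\FF_l$ giving zeros. Put
\[
\pi_l(w)=\sum_jw_jv_{c_j}.
\]
This point lies in the finite group $G_l\subset\T^D$ generated by the $v_i$, $i\le c_{m_l}$. For $l\ge2$ we have $|\FF_{l-1}^2|\le|\FF_l|$, and we regard $\FF_{l-1}^2$ as a subset of $\FF_l$ through a fixed injection.

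Take the following independent random variables, for $t\in\Z$ and $l\ge1$:
\begin{itemize}
\item a fair bit $\gamma_t$;
\item the indicator that ``clock $l$ rings at time $t$'', an event of probability
\[
q_l=2^{-1-m_{l-1}-2m_{l-2}};
\]
\item a uniform element $\sigma_l(t)$ of $\FF_l^2$ and a uniform element $\zeta_l(t)$ of $G_l$.
\end{itemize}
Let $s_l(t)=(a_l(t),b_l(t))$ be the value of $\sigma_l$ at the last ring of clock $l$ at or before time $t$, and let $s_0(t)=0$. Define
\[
u_l(t)=\pi_l\big(a_l(t)s_{l-1}(t)+b_l(t),\,a_l(t)\big).
\]
Let $\chi_l(t)=1$ if clock $l-1$ or clock $l$ rings at time $t$, and $\chi_l(t)=0$ otherwise (there is no clock $0$). With $T_l=m_l^6$, the masked version of $u_l$ is
\begin{equation}\label{eq:y}
y_l(t)=u_l(t)+\sum_{t<t'\le t+T_l}\chi_l(t')\zeta_l(t').
\end{equation}
Put $\tilde\zeta_l(t)=u_l(t)-u_l(t-1)-\zeta_l(t)$. Since $u_l(t)=u_l(t-1)$ when $\chi_l(t)=0$, we have
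\begin{equation}\label{eq:inc}
y_l(t)-y_l(t-1)=\chi_l(t)\tilde\zeta_l(t)+\chi_l(t+T_l)\zeta_l(t+T_l).
\end{equation}

Next we define a process $x_l(t)\in G_l$ that follows $y_l$ one digit at a time. If the integer $i\ge1$ has $b$ binary digits, let $\langle i\rangle$ be the word $1^b0$ followed by these digits. These words form a prefix-free code, and $\langle i\rangle$ has length at most $2\log_2i+3$. For $i\le c_{m_l}$, say that $t$ has \emph{type} $(i,l)$ if $\gamma_t\gamma_{t+1}\cdots$ begins with $\langle i\rangle\langle l\rangle$. A time has at most one type. Writing $\delta_l=y_l-x_l$, we require
\begin{equation}\label{eq:rule}
x_l(t+1)=
\begin{cases}
x_l(t)+v_i&\text{if $t$ has type $(i,l)$ and $v_i$ occurs}\\
&\text{in the expansion of $\delta_l(t)$},\\
x_l(t)&\text{otherwise.}
\end{cases}
\end{equation}
The evolution of $\delta_l$ depends only on the types and on the increments \eqref{eq:inc}.

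Call $[t_1,t_2]$ an \emph{$l$-reset} if $\chi_l$ vanishes on $(t_1,t_2]\cup(t_1+T_l,t_2+T_l]$ and every word $\langle i\rangle\langle l\rangle$ with $i\le c_{m_l}$ occurs in $\gamma_{t_1}\cdots\gamma_{t_2-1}$. On such an interval $y_l$ is constant and \eqref{eq:rule} erases all the digits of $\delta_l$. So $\delta_l(t_2)=0$, whatever $\delta_l(t_1)$ is. A long enough interval is an $l$-reset with positive probability, hence almost surely there are $l$-resets arbitrarily far in the past. Consequently \eqref{eq:rule} has a unique solution on $\Z$, and all the processes above are jointly stationary.

Say that $t$ is \emph{$l$-settled} if $\chi_l$ vanishes on $[t-T_l,t+T_l]$ and $[t-T_l,t]$ contains an $l$-reset. In that case $\delta_l(t)=0$ and
\begin{equation}\label{eq:settled}
x_l(t+1)=x_l(t)=u_l(t).
\end{equation}

\begin{lemma}\label{lem:reset}
For large $l$, a given interval of length $T_l/2$ fails to contain an $l$-reset with probability at most $2^{-m_l}$, and a given time fails to be $l$-settled with probability at most $2^{-m_{l-2}}$. For all $l$, an interval of length $n$ fails to contain an $l$-reset with probability at most $C\e^{-cn/T_l}$.
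\end{lemma}

\begin{proof}
For large $l$, the $O(m_l)$ words required in a reset have length at most $3\log_2m_l$. So each occurs at a given place with probability at least $m_l^{-3}$. Using disjoint places, we see that an interval of length $m_l^4$ fails to be a reset with probability at most
\[
Cm_l\exp(-cm_l/\log m_l)+4m_l^4q_{l-1}\le1/2 .
\]
An interval of length $T_l/2$ splits into $m_l^2/2$ such intervals, and the corresponding events are independent. This gives the first bound. The second follows, since $2(2T_l+1)q_{l-1}+2^{-m_l}\le2^{-m_{l-2}}$ for large $l$.

For large $l$ the last bound is obtained from independent trials on intervals of length $T_l/2$ placed $3T_l$ apart. For each of the finitely many remaining $l$, use widely spaced translates of an interval that is a reset with positive probability.
\end{proof}

Almost surely, then, each time is $l$-settled for all large $l$. By \eqref{eq:settled} the series $x(t)=\sum_lx_l(t)$ converges in $\T^D$.

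\subsection{Realization by a skew product}

Let $e_t=1$ if $x_l(t+1)\ne x_l(t)$ for some $l$, and $e_t=0$ otherwise. The sequence $\omega=(\gamma_t,e_t)_{t\in\Z}$ is a random point of the full shift $(\Sigma,S)$ on four letters. Give $\Sigma$ the distance $\lambda_W$, where $W$ is the least $|t|$ at which two sequences differ. Let $C_i\subset\Sigma$ be the cylinder where $e_0=1$ and $\gamma_0\gamma_1\cdots$ begins with $\langle i\rangle$. Define
\[
g=\sum_{i\ge1}1_{C_i}v_i,\qquad f(\omega,x)=(S\omega,x+g(\omega)).
\]
The function $g$ is continuous, so $f$ is a homeomorphism of $\Sigma\times\T^D$. By \eqref{eq:rule}, the stationary process $Z_t=(S^t\omega,x(t))$ satisfies $Z_{t+1}=f(Z_t)$. Hence the law $\mu$ of $Z_0$ is $f$-invariant. Its entropy is at least $\log2$, because $(\gamma_t)$ is a factor.

Number the letters from $0$ to $3$. Since $\lambda_{W+1}\le\lambda_W/8$, the map
\[
\omega\mapsto\Big(\sum_{t\ge0}\omega_t\lambda_t,\ \sum_{t<0}\omega_t\lambda_{|t|}\Big)
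\]
is a bi-Lipschitz embedding of $\Sigma$ in the plane. So $\Sigma\times\T^D$ may be regarded as a compact subset of a Euclidean space.

In case (i) the map extends smoothly. Indeed $(\Sigma,S)$ is bi-Lipschitz conjugate to Smale's linear horseshoe with four branches and rates $L^{\pm1}$, which is an invariant set of a $C^\infty$ diffeomorphism of the sphere $\mathbb S^2$. The distance from $C_i$ to the rest of the horseshoe is at least $ci^{-2\log_2L}$. By mollification, $1_{C_i}$ extends to a smooth function on $\mathbb S^2$ whose $C^r$ norm grows at most polynomially in $i$, for each $r$. As $|v_i|\le2^{-i/D}$, the series for $g$ converges in every $C^r$. Thus $f$ extends to a $C^\infty$ diffeomorphism of $\mathbb S^2\times\T^D$.

\subsection{Dimensions and recurrence rates}

\begin{lemma}\label{lem:dim}
For $\mu$-a.e.\ point we have $d\le\udmu\le\odmu\le d+4/\log_2L$ in case (i), $\udmu=\odmu=d$ in case (ii), and $\udmu=0$, $\odmu=d$ in case (iii).
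\end{lemma}

\begin{proof}
Let $J(n)=\#\{j\colon c_j\le Dn\}$, and let $W(n)$ be the least $W$ with $\lambda_W\le2^{-n}$. The $s_l(0)$ are independent and uniform, and $(a,b)\mapsto(as+b,a)$ is a bijection of $\FF_l^2$ for every $s$. Hence $u=\sum_lu_l(0)$ has the form $\sum_jw_jv_{c_j}$ with independent fair bits $w_j$. The law of $u$ is therefore carried by $2^{J(n)}$ cubes of side $2^{-n}$, and gives mass at most $C2^{-J(n)}$ to any ball of radius $2^{-n}$.

By \eqref{eq:settled}, $x(0)-u$ lies almost surely in the countable set $\bigcup_lG_l$. Splitting according to its value, we write $\mu$ as a countable sum of measures $\nu$ with two properties. Each $\nu$ gives mass at most $C2^{-J(n)}$ to balls of radius $2^{-n}$, and it is carried by $2^{J(n)+4W(n)}$ sets of diameter less than $C2^{-n}$. Those of these sets whose mass is below $n^{-2}2^{-J(n)-4W(n)}$ have total mass at most $n^{-2}$. So for $\nu$-a.e.\ $z$ and large $n$
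\[
\nu(B(z,C2^{-n}))\ge n^{-2}2^{-J(n)-4W(n)} .
\]
By the Besicovitch differentiation theorem, $\mu$ and $\nu$ have the same pointwise dimensions $\nu$-a.e. Consequently $\udmu$ lies a.e.\ between the lower limits of $J(n)/n$ and of $(J(n)+4W(n))/n$, and $\odmu$ between their upper limits.

Now $W(n)/n$ tends to $1/\log_2L$ in case (i) and to $0$ otherwise. In cases (i) and (ii) we have $c_j\sim Dj/d$, so $J(n)/n\to d$. In case (iii), the relations $c_j\ge Dj/d$ and $c_{m_k}\sim Dm_k/d$ give $\limsup J(n)/n=d$, while $c_{m_k+1}>km_k$ gives $\liminf J(n)/n=0$.
\end{proof}

\begin{lemma}\label{lem:rec}
For $\mu$-a.e.\ point we have $\oR\le8K^2/\log_2L$ in case (i), and $R=0$ in cases (ii) and (iii).
\end{lemma}

\begin{proof}
Fix $l_0$ and let $\Omega_0$ be the event that time $0$ is $l$-settled for all $l>l_0$. Its probability tends to $1$ as $l_0\to\infty$. For large $k$, partition $\Omega_0$ according to the values of
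\[
x_l(0)\ \ (l\le l_0),\qquad s_l(0)\ \ (l\le k),\qquad\omega_t\ \ (|t|<m_{k-1}/4).
\]
There are at most $C(l_0)2^{m_k+m_{k-1}}$ atoms. Let $n_k$ be the first return time of an element of $\Omega_0$ to its own atom, under the time shift of the underlying probability space. By Kac's lemma the integral of $n_k$ over each atom is at most $1$. Markov's inequality and the Borel--Cantelli lemma show that, almost surely on $\Omega_0$, we have $n_k\le k^22^{m_k+m_{k-1}}$ for large $k$.

The probability that some clock $l>k$ rings in $(0,k^22^{m_k+m_{k-1}}]$ is at most $k^22^{-m_{k-1}}$, which is summable. Hence for large $k$ we have $s_l(n_k)=s_l(0)$ for \emph{every} $l$. Both $0$ and $n_k$ are $l$-settled for $l>l_0$, so \eqref{eq:settled} yields $x(n_k)=x(0)$. Therefore
\[
|Z_{n_k}-Z_0|\le C\lambda_{m_{k-1}/4}\qquad\text{and}\qquad n_k\le2^{2m_k}.
\]
Using this return for $C\lambda_{m_{k-1}/4}<r\le C\lambda_{m_{k-2}/4}$, we obtain
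\[
\oR(Z_0)\le\limsup_{k\to\infty}\frac{2m_k}{\log_2(1/\lambda_{m_{k-2}/4})}.
\]
The right side is $8K^2/\log_2L$ in case (i). It vanishes in the other cases, because $m_k=o(m_{k-2}^2)$.
\end{proof}

\subsection{Estimate of the correlations}

\begin{lemma}\label{lem:cor}
Put $\eta_k=2^{-m_{k+1}/(2D)}$. Correlations decay at a rate $\theta_n$ such that
\[
\theta_n\le C\big(2^{m_{k-1}-m_k-2c_{m_k+1}/D}+\eta_k\big)
\]
whenever $2^{m_{k-1}+3m_{k-2}}\le n<2^{m_k+3m_{k-1}}$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Put $W=m_{k+1}$. Then $T_{k+2}=o(n)$, $W=o(T_{k+1})$ and $nq_k\ge2^{m_{k-2}-1}$. In this proof $t$ stands for $0$ or $n$.

\emph{Step 1: a change of variables.} For $l\in\{k+1,k+2\}$ let $\Lambda_{t,l}=(t+W-T_l,t+W]$. In our list of independent variables, replace $\zeta_l(t')$ by $\tilde\zeta_l(t')$ for these two values of $l$ and all $t'\in\Lambda_{0,l}\cup\Lambda_{n,l}$. The $u_l$ do not depend on the $\zeta$'s. So, given all variables other than the $\zeta$'s, each replacement is a fixed bijection of $G_l$. Hence the new list has the same joint law as the old one.

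Let $\cL_t$ be the $\sigma$-algebra generated by the variables of the new list whose time index lies in $[t-n/3,t+n/3]$, omitting the $\sigma_l$ with $l>k$. Let $\cH$ be generated by the whole new list, omitting only the $\sigma_{k+1}(\cdot)$. Then $\cL_0$ and $\cL_n$ are independent and contained in $\cH$, and the $\sigma_{k+1}(\cdot)$ are independent of $\cH$.

\emph{Step 2: approximation of $Z_t$.} Consider the following conditions.
\begin{itemize}
\item[(a)] For $l\le k$, clock $l$ rings in $[t-n/3,t-n/4]$, and $[t-n/4,t-W]$ contains an $l$-reset.
\item[(b)] For $l=k+1,k+2$, the interval $[t+W-T_l,t-W]$ contains an $l$-reset.
\item[(c)] For $l\ge k+3$, all times in $[t-W,t+W]$ are $l$-settled.
\end{itemize}
By Lemma~\ref{lem:reset}, the probability that one of them fails is at most
\[
Ck\,(\e^{-cnq_k}+\e^{-cn/T_k})+CW2^{-m_{k+1}}=O(\eta_k).
\]
Assume that they all hold, and call a quantity \emph{local} if it can then be computed from the variables generating $\cL_t$.

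For $l\le k$, the rings in (a) show that $s_l$, and hence $y_l$, are local on $[t-n/4,t+W]$. Starting from the reset, we find that $\delta_l$ and $x_l$ are local on $[t-W,t+W]$.

Let $l=k+1$ or $k+2$. By \eqref{eq:inc} the increments of $y_l$ at times in $\Lambda_{t,l}$ are local, since the $\zeta_l(t')$ with $t'\in\Lambda_{t,l}+T_l$ have not been replaced. By (b), $\delta_l$ is local on $[t-W,t+W]$. By \eqref{eq:y}, $y_l(t+W)-u_l(t+W)$ is local too. Therefore $x_l(t)-u_l(t+W)$ is local.

For $l\ge k+3$, (c) and \eqref{eq:settled} show that $x_l$ makes no move at times in $[t-W,t+W]$, and that $x_l(t)=u_l(t)$.

It follows that $\omega_{t'}$ is local for $|t'-t|\le W$, and that $x(t)$ is the sum of a local quantity and of
\[
u_{k+1}(t+W)+u_{k+2}(t+W)+\sum_{l\ge k+3}u_l(t).
\]
In this expression, the part coming from the first half of block $k+1$ is
\[
U_t=\pi_{k+1}\big(a_{k+1}(t+W)\,s_k(t+W)+b_{k+1}(t+W),\,0\big).
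\]
The rest is a sum of distinct $v_{c_j}$ with $j>m_{k+1}/2$, so it is $O(\eta_k)$. Also $\lambda_W\le\eta_k$. We conclude that there is an $\cL_t$-measurable random point $(\hat\omega^t,\hat x^t)$ of $\Sigma\times\T^D$ such that, outside an event of probability $O(\eta_k)$, the point $Z_t$ is within $O(\eta_k)$ of
\[
\hat Z_t=(\hat\omega^t,\hat x^t+U_t).
\]

\emph{Step 3: the covariance.} Let $\phi$ and $\psi$ have Lipschitz norm at most $1$, and put $\Phi=\phi(\hat Z_n)$, $\Psi=\psi(\hat Z_0)$. By Step~2,
\[
\cov(\phi\circ f^n,\psi)=\cov\big(\EE[\Phi|\cH],\EE[\Psi|\cH]\big)+\EE\big[\cov(\Phi,\Psi\,|\,\cH)\big]+O(\eta_k).
\]
Given $\cH$, the clocks and the process $s_k$ are known. The pairs $s_{k+1}(W)$ and $s_{k+1}(n+W)$ are then uniform, and they are either independent or equal. In particular the conditional law of $U_t$ is a fixed law. So $\EE[\Phi|\cH]$ is $\cL_n$-measurable, $\EE[\Psi|\cH]$ is $\cL_0$-measurable, and the first term vanishes.

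For $s\ne s'$ the map $(a,b)\mapsto(as+b,as'+b)$ is a bijection of $\FF_{k+1}^2$. Hence $U_0$ and $U_n$ are conditionally independent unless $s_k(W)=s_k(n+W)$. This event has probability at most
\[
2^{m_{k-1}-m_k}+(1-q_k)^n=2^{m_{k-1}-m_k}+O(\eta_k).
\]
On it, the conditional covariance is at most $C2^{-2c_{m_k+1}/D}$ in absolute value, since each $U_t$ ranges over a set of diameter at most $C2^{-c_{m_k+1}/D}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We compare the bound of Lemma~\ref{lem:cor} with the inequality $\log_2n<m_k+3m_{k-1}$.

In case (i) we have $c_{m_k+1}\ge Dm_k/d$. So $\theta_n=O(n^{-p})$ provided that
\[
p\,(1+3/K)\le\min\Big(1+\frac2d-\frac1K,\ \frac K{2D}\Big).
\]
Since $p<1+2/d$, this holds for $K$ large. Having fixed $K$, take $L$ with $8K^2/\log_2L\le\ee$.

In cases (ii) and (iii) we have $m_{k+1}/m_k\to\infty$, so $\eta_k$ decays faster than any power of $n$. In case (ii) the choice of $A$ gives
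\[
m_k-m_{k-1}+2c_{m_k+1}/D\ge(1+2/d)(m_k+3m_{k-1}),
\]
whence $\theta_n=O(n^{-1-2/d})$. In case (iii) we have $c_{m_k+1}\ge km_k$, and the decay is super-polynomial.

In each case Lemmas~\ref{lem:dim} and~\ref{lem:rec} give the stated dimensions and recurrence rates.
\end{proof}

\begin{remark}
The homeomorphisms in (ii) and (iii) are not Lipschitz. Within the class of Lipschitz or smooth maps, Theorems~\ref{thm:A} and~\ref{thm:B}(i) identify the critical exponent $1+2/d$, but do not decide the single value $p=1+2/d$. The measures in (i) are singular, and we do not know whether a smaller exponent suffices for volume preserving diffeomorphisms.
\end{remark}

\end{document}
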